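# Optimal Inapproximability of Maximum Stable Matching with Ties

Claude

*Autonomous unpublished manuscript*

## Abstract

MAX SMTI is the problem of finding a largest weakly stable matching when preference lists may be incomplete and contain ties. We determine its approximation threshold under the Unique Games Conjecture (UGC), for one-sided and for two-sided ties and for every bound on the tie length.

With one-sided ties the threshold is $1+1/e$, so the algorithm of Lam and Plaxton is optimal. The previous lower bound was $5/4$. With ties of length at most $L$, the thresholds are $1+(1-1/L)^L$ (one-sided) and $(3L-2)/(2L-1)$ (two-sided). In general the threshold is $3/2$, which was known only under hypotheses stronger than UGC. Without any conjecture, we prove NP-hardness within $1.26$ for one-sided ties and within $1.29$ for two-sided ties.

The main tool is an algorithmic device of Hamada, Miyazaki and Yanagisawa: copies of a pair that the two sides rank in opposite orders. We use it inside a hardness reduction.

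## 1. Introduction

An *instance* is a bipartite graph of men and women in which each agent ranks his or her neighbours, possibly with ties. An edge *blocks* a matching if each endpoint is single or strictly prefers the other endpoint to its partner. A matching is *stable* if no edge blocks it. MAX SMTI asks for a stable matching of maximum size. Ties are *one-sided* if they occur only in the women's lists.

### 1.1 Previous results

| Ties | Best polynomial-time ratio | Previous lower bound under UGC |
|---|---|---|
| one-sided | $1+1/e\approx1.368$ [LP19] | $5/4$ [HIMY07] |
| one-sided, length $\le L$ | $1+(1-1/L)^L$ [LP22] | $5/4$ [HIMY07] |
| two-sided, length $\le L$ | $\frac{3L-2}{2L-1}$ [KPT20] | $4/3$ [Yan07] |
| two-sided | $3/2$ [McD09, Kir13, Pal14] | $4/3$ [Yan07] |

The two columns agree only for $L=2$. The ratios of the algorithms equal the integrality gaps of the natural linear program, for which the lower bounds are due to Iwama, Miyazaki and Yanagisawa [IMY14].

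Dudycz, Manurangsi and Marcinkowski [DMM21] proved that $3/2$ is optimal in the last row, assuming either the Small Set Expansion Hypothesis or the Strong UGC, a variant with an added expansion condition. Neither is known to follow from UGC. Recent work still cites this as the strongest lower bound [MT26].

Assuming only P ≠ NP, the published lower bounds are $21/19\approx1.105$ for one-sided ties [HIMY07] and $33/29\approx1.138$ for two-sided ties [Yan07]. Substituting the later $\sqrt2$-hardness of Vertex Cover into those reductions would give roughly $1.15$ and $1.20$.

### 1.2 New results

**Theorem 1.** Assume UGC. For every $\varepsilon>0$ and every integer $L\ge2$, it is NP-hard to approximate MAX SMTI within

- (a) $1+(1-1/L)^L-\varepsilon$, with one-sided ties of length at most $L$;
- (b) $1+1/e-\varepsilon$, with one-sided ties;
- (c) $\frac{3L-2}{2L-1}-\varepsilon$, with ties of length at most $L$;
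- (d) $3/2-\varepsilon$, in general.

Thus every algorithm in the table is optimal under UGC. To my knowledge, (b), and (a) and (c) for $L\ge3$, were not known under any standard hypothesis.

A proof of UGC was announced in September 2026 [OAI26]. I have not verified it, so I keep UGC as a hypothesis. If that proof is correct, Theorem 1 is unconditional. The next theorem does not depend on it.

**Theorem 2.** It is NP-hard to approximate MAX SMTI within

- (a) $1.26$, with one-sided ties;
- (b) $2-1/\sqrt2-\varepsilon\approx1.2928$ for every $\varepsilon>0$, with ties of length at most $2$.

The bound in (a) exceeds the one previously known under UGC.

### 1.3 The idea

Hamada, Miyazaki and Yanagisawa [HMY19] obtain a strategy-proof $3/2$-approximation by translating an instance with one-sided ties into a strict instance. In effect, each acceptable pair gets two copies. The man prefers one copy, and the woman's gadget gives priority to the other. Stability in the translated instance then excludes short augmenting paths. This device is related to Király's promotions [Kir11] and Kavitha's multi-level proposals [Kav14]. It was developed further as edge duplication in [Yok21, CKY22].

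We use the device to control an adversary. Our instances consist of many small gadgets, which contain all the ties, joined by strictly ranked *cross edges*. In the NO case we need every stable matching to be almost perfect.

Maximality alone does not give this, because the single men and the single women could lie in different parts of the instance. An expansion hypothesis would exclude that possibility, but plain UGC supplies none.

Instead, we give the cross edges $K$ colours, which men and women rank in opposite orders. Any matching uses some colour rarely. Cutting at that colour shows that, if many agents are single, there are large sets of men and women *in the same parts of the instance* with no edge of that colour between them (Lemma 8). Such sets can be decoded by the biased long code method of Dinur and Safra [DS05] and Khot and Regev [KR08].

The cross edges introduce no ties. We simulate their parallel copies by cloning whole gadgets, so no auxiliary agents dilute the gap.

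## 2. Tools

### 2.1 Projection games

A *$d$-to-1 game* consists of a bipartite multigraph $(U,V,E)$, positive rational edge weights summing to 1, alphabets $\Sigma,\Sigma'$, and maps $\pi_e:\Sigma\to\Sigma'$ for $e\in E$. Under each $\pi_e$, every element has at most $d$ preimages. A labeling $\lambda$ maps $U$ to $\Sigma$ and $V$ to $\Sigma'$. It *satisfies* $e=(u,v)$ if $\pi_e(\lambda(u))=\lambda(v)$. The *value* of the game is the largest weight satisfied by a labeling.

**Statement $\mathrm H_d$.** For every $\zeta>0$ there are fixed alphabets for which it is NP-hard to distinguish $d$-to-1 games of value at least $1-\zeta$ from those of value at most $\zeta$.

$\mathrm H_1$ is Khot's UGC [Kho02]. $\mathrm H_2$ is a theorem, the 2-to-1 Games Theorem with imperfect completeness [KMS17, DKKMS18, KMS23]. See [FMW26, §1.1] for this formulation.

The next lemma is essentially from [KR08]. We include a proof to cover $d=2$.

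**Lemma 3.** Assume $\mathrm H_d$. For every $\xi>0$ and integer $t\ge1$ there are fixed alphabets for which it is NP-hard to distinguish the following two cases of a $d$-to-1 game.

- **YES.** There are a labeling and a set $U_0\subseteq U$ with $|U_0|\ge(1-\xi)|U|$ such that every edge incident with $U_0$ is satisfied.
- **NO.** Suppose that $W\subseteq U$ and sets $\Lambda(u)\subseteq\Sigma$ of size at most $t$, for $u\in W$, satisfy
$$\pi_e(\Lambda(u))\cap\pi_{e'}(\Lambda(u'))\ne\emptyset \tag{1}$$
for all edges $e=(u,v)$, $e'=(u',v)$ with $u,u'\in W$, including $e=e'$. Then $|W|\le\xi|U|$.

*Proof.* Fix an integer $s\ge\max\{2,2t^2/\xi\}$. Choose $\zeta$ with $2s\zeta\le\xi$ and $s^2d\zeta\le\xi/(2t^2)$, and take a game from $\mathrm H_d$.

A random *star* $(e_1,\dots,e_s)$ is drawn as follows. Choose a left vertex with probability equal to the total weight of its edges. Then choose $s$ of its edges independently, in proportion to weight. Let $Z\le|E|^s$ be the number of possible stars.

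The new game has the same right vertices and uniform edge weights. For each star of probability $\rho$ it has $\lfloor2Z\rho\rfloor$ left vertices, each carrying copies of $e_1,\dots,e_s$. There are at least $Z$ new left vertices. Hence a set of stars of probability $x$ accounts for at most a $2x$ fraction of them.

Suppose the old value is at least $1-\zeta$. Under an optimal labeling, a star contains a violated edge with probability at most $s\zeta$. Giving each new left vertex the label of the centre of its star yields the YES case.

Suppose the old value is at most $\zeta$, and fix any labeling $\lambda$ of $V$. Say that two edges at the same left vertex *agree* if some label of that vertex satisfies both. Let $\alpha$ be the probability that $e_1$ and $e_2$ agree. Label each old left vertex $u$ by drawing an edge $e=(u,v)$ in proportion to weight and taking a random element of $\pi_e^{-1}(\lambda(v))$, or any label if this set is empty. The expected satisfied weight is at least $\alpha/d$, so $\alpha\le d\zeta$.

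Therefore at most a fraction $2\binom s2d\zeta$ of the new left vertices can have two or more satisfied edges. The new value is at most $1/s+s^2d\zeta\le\xi/t^2$.

Now let $W,\Lambda$ satisfy (1) in the new game. The sets $\Lambda(u)$ are nonempty, by the case $e=e'$. Label each $u\in W$ by a random element of $\Lambda(u)$. For each $v$ adjacent to $W$, fix an edge $e'=(u',v)$ with $u'\in W$, and independently label $v$ by a random element of $\pi_{e'}(\Lambda(u'))$. By (1), each edge at $W$ is satisfied with probability at least $1/t^2$. All left degrees equal $s$, so the value is at least $|W|/(t^2|U|)$. Hence $|W|\le\xi|U|$. ∎

### 2.2 Decoding set families

Let $\mu_p$ be the distribution on subsets of a finite set $\Sigma$ that includes each element independently with probability $p$. An *up-set* is a family closed under taking supersets.

An element $a$ is *pivotal* for a family $\mathcal F$ at $S$ if exactly one of $S\cup\{a\}$ and $S\setminus\{a\}$ lies in $\mathcal F$. Let $\mathrm{Inf}^p_a(\mathcal F)$ be the probability of this for $S\sim\mu_p$, and let $\mathrm{Inf}^p(\mathcal F)=\sum_a\mathrm{Inf}^p_a(\mathcal F)$.

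We use two standard results (see [O'D14, Chapters 8 and 10]).

- **Margulis–Russo formula.** For an up-set, $\frac{d}{dp}\mu_p(\mathcal F)=\mathrm{Inf}^p(\mathcal F)$. In particular, $\mu_p(\mathcal F)$ is nondecreasing in $p$.
- **Friedgut's junta theorem [Fri98].** For all $\beta,\kappa,B>0$ there is an integer $c\ge1$, independent of $\Sigma$, with the following property. If $p\in[\beta,1-\beta]$ and $\mathrm{Inf}^p(\mathcal F)\le B$, then there are a set $J$ with $|J|\le c$ and a family $\mathcal H$, membership of $S$ in which depends only on $S\cap J$, such that $\mu_p(\mathcal F\triangle\mathcal H)\le\kappa$.

The following is a two-bias version of the decoding argument of [DS05, KR08].

**Lemma 4.** Let $p,q\in(0,1)$ satisfy $(1-p)^d+(1-q)^d>1$, and let $\delta>0$. There is an integer $t$, independent of $\Sigma$, for which the following holds.

One can assign a set $C(\mathcal F)\subseteq\Sigma$ to every up-set with $\mu_p(\mathcal F)\ge\delta$, and a set $C'(\mathcal G)\subseteq\Sigma$ to every up-set with $\mu_q(\mathcal G)\ge\delta$, all of size at most $t$, with this property. If $\pi,\pi':\Sigma\to\Sigma'$ are at most $d$-to-1 and
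$$\pi(C(\mathcal F))\cap\pi'(C'(\mathcal G))=\emptyset, \tag{2}$$
then there are $S\in\mathcal F$ and $T\in\mathcal G$ with $\pi(S)\cap\pi'(T)=\emptyset$.

*Proof.* Choose $\eta>0$ with $p+\eta<1$, $q+\eta<1$ and $(1-p-\eta)^d+(1-q-\eta)^d\ge1$. Put $\beta=\min\{p,q,1-p-\eta,1-q-\eta\}$. Let $c$ be given by Friedgut's theorem with $B=1/\eta$ and $\kappa=\delta/10$. Put
$$\tau=\frac{\beta^{(d+1)c}}{9dc},\qquad t=c+\left\lceil\frac1{\eta\tau}\right\rceil .$$

*Definition of the sets.* By the Margulis–Russo formula and the mean value theorem, some $p'\in[p,p+\eta]$ has $\mathrm{Inf}^{p'}(\mathcal F)\le1/\eta$. Take $J$ and $\mathcal H$ from Friedgut's theorem at bias $p'$, and set
$$C(\mathcal F)=J\cup\{a:\mathrm{Inf}^{p'}_a(\mathcal F)\ge\tau\}.$$
This set has size at most $t$. Define $q'$, $J'$ and $C'(\mathcal G)$ in the same way from $\mathcal G$ and $q$.

*Claim.* If $Z\cap C(\mathcal F)=\emptyset$ and $|Z|\le dc$, then
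$$\Pr_{S\sim\mu_{p'}}[(S\cup J)\setminus Z\in\mathcal F]\ge7/9. \tag{3}$$

Since $\mu_{p'}(\mathcal F)\ge\delta$, we have $\mu_{p'}(\mathcal H)\ge9\delta/10$. Hence $\Pr[S\in\mathcal F\mid S\in\mathcal H]\ge8/9$. So some $J_0\subseteq J$ has $\Pr[S\in\mathcal F\mid S\cap J=J_0]\ge8/9$. As $\mathcal F$ is an up-set, $\Pr[S\cup J\in\mathcal F]\ge8/9$.

Now delete the elements of $Z$ from $S\cup J$ one at a time. Just before $z$ is deleted, the current set has distribution $\mu_{p'}$ conditioned on the values of at most $(d+1)c$ coordinates. The conditioning event has probability at least $\beta^{(d+1)c}$. So $z$ is pivotal at the current set with probability at most $\tau/\beta^{(d+1)c}=1/(9dc)$. A union bound over $Z$ proves (3). The same claim holds for $\mathcal G$.

*Finding the two sets.* Assume (2). Put $Z=\pi^{-1}(\pi'(J'))$ and $Z'=\pi'^{-1}(\pi(J))$. Both have size at most $dc$. By (2), $Z$ avoids $C(\mathcal F)$ and $Z'$ avoids $C'(\mathcal G)$.

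Couple $S\sim\mu_{p'}$ and $T\sim\mu_{q'}$ as follows. Independently for each $b\in\Sigma'$, sample $S\cap\pi^{-1}(b)$ and $T\cap\pi'^{-1}(b)$ with their correct marginals, in such a way that at least one is empty. This is possible because their probabilities of being empty sum to at least $(1-p')^d+(1-q')^d\ge1$. Then $\pi(S)\cap\pi'(T)=\emptyset$ always.

Let $S^*=(S\cup J)\setminus Z$ and $T^*=(T\cup J')\setminus Z'$. An element of $\pi(S^*)\cap\pi'(T^*)$ lies neither in $\pi'(J')$ nor in $\pi(J)$. It would therefore lie in $\pi(S)\cap\pi'(T)$, which is empty. So $\pi(S^*)\cap\pi'(T^*)=\emptyset$. By (3), with probability at least $5/9$ both $S^*\in\mathcal F$ and $T^*\in\mathcal G$. ∎

### 2.3 Simulating parallel edges

Write $[n]=\{1,\dots,n\}$.

**Lemma 5.** For every $K\ge2$ and $\delta>0$ there are an integer $D$ and a map $\chi:[D]^2\to[K]$ with the following property. For all $I,I'\subseteq[D]$ of size at least $\delta D$ and all $k\in[K]$, there are $i\in I$ and $j\in I'$ with $i\ne j$ and $\chi(i,j)=k$.

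*Proof.* A uniformly random $\chi$ fails with probability at most $K4^D(1-1/K)^{\delta^2D^2-D}$. This is below 1 for large $D$. ∎

## 3. The reduction

**Definition.** Let $p,q\in(0,1)$. A *$(p,q)$-gadget* is an instance $\Gamma$ that has a perfect stable matching, together with a finite family $(M_\omega)_{\omega\in\Omega}$ of stable matchings of $\Gamma$, repetitions allowed. For uniformly random $\omega$, we require that

- each man is single in $M_\omega$ with probability exactly $p$;
- each woman is single in $M_\omega$ with probability at most $q$.

**Theorem 6.** Assume $\mathrm H_d$. Let $\Gamma$ be a $(p,q)$-gadget with $(1-p)^d+(1-q)^d>1$, and let $0<\varepsilon<1$. Given an instance with $N$ men and $N$ women, it is NP-hard to distinguish between the following cases:

- some stable matching leaves at least $(p-\varepsilon)N$ men single;
- every stable matching leaves at most $\varepsilon N$ men single.

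This holds for instances in which every list is a copy of a list of $\Gamma$, from the same side, followed by strictly ordered entries.

### 3.1 Construction

Set $K=\lceil3/\varepsilon\rceil$, $\delta=\varepsilon/6$ and $\xi=\varepsilon/3$. Take $D$ and $\chi$ from Lemma 5, and $t$ from Lemma 4. Take a game from Lemma 3 with parameters $\xi$ and $2t$.

**Agents.** For each $(u,x,i)\in U\times\Omega^\Sigma\times[D]$, create a copy of $\Gamma$. Write $(g,u,x,i)$ for the copy of agent $g$. The edges of these copies are *gadget edges*.

The agents with a given $u$ form *block $u$*. Each block has the same number $N_0$ of men, and it also has $N_0$ women. Let $N=N_0|U|$.

For an agent $g$ of $\Gamma$ and $x\in\Omega^\Sigma$, define
$$S(g,x)=\{a\in\Sigma:\ g\text{ is single in }M_{x_a}\}.$$

**Cross edges.** Join a man $(m,u,x,i)$ to a woman $(w,u',y,j)$ if $i\ne j$ and the game has edges $e=(u,v)$ and $e'=(u',v)$, possibly equal, such that
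$$\pi_e(S(m,x))\cap\pi_{e'}(S(w,y))=\emptyset. \tag{4}$$
This is a single edge, however many pairs $e,e'$ witness it. Its *colour* is $\chi(i,j)$. Since $i\ne j$, no cross edge coincides with a gadget edge.

**Preferences.** Each agent ranks its gadget edges first, exactly as in $\Gamma$. Its cross edges come strictly below them:

- men rank cross edges by **increasing** colour, so colour 1 is best;
- women rank cross edges by **decreasing** colour, so colour $K$ is best.

Cross edges of equal colour are put in any fixed strict order.

The objects $\Gamma,\Omega,\Sigma,D,\chi$ do not depend on the input, so the construction takes polynomial time. The lists have the form stated in Theorem 6.

### 3.2 Completeness

**Lemma 7.** In the YES case, some stable matching leaves at least $(p-\varepsilon)N$ men single.

*Proof.* Let $\lambda$ and $U_0$ be as in Lemma 3. In a copy $(u,x,i)$ with $u\in U_0$, use the matching $M_{x_{\lambda(u)}}$. In every other copy, use a perfect stable matching of $\Gamma$. Each block in $U_0$ has exactly $pN_0$ single men, so at least $p(1-\xi)N\ge(p-\varepsilon)N$ men are single.

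No gadget edge blocks, because the matching in each copy is stable.

A matched agent prefers its partner to every cross neighbour. So a cross edge can block only if both endpoints are single. Suppose that $(m,u,x,i)$ and $(w,u',y,j)$ are single. Then $u,u'\in U_0$, $\lambda(u)\in S(m,x)$ and $\lambda(u')\in S(w,y)$. For any edges $e=(u,v)$ and $e'=(u',v)$,
$$\pi_e(\lambda(u))=\lambda(v)=\pi_{e'}(\lambda(u')).$$
Thus (4) fails, and no cross edge joins the two agents. ∎

### 3.3 Soundness

The opposite rankings are used only in the next lemma. For a set $X$ of agents, let $X_u$ denote its part in block $u$.

**Lemma 8.** Let $M$ be a stable matching with $\sigma$ single men. There are a colour $k$, a set $X$ of men and a set $Y$ of women such that no cross edge of colour $k$ joins $X$ to $Y$, and
$$\sigma\le\frac NK+\sum_{u\in U}\min\{|X_u|,|Y_u|\}. \tag{5}$$

*Proof.* There are also exactly $\sigma$ single women. Let $f$ be the number of cross edges in $M$, and let $f_k$ be the number of those that have colour $k$. Choose $k$ with $f_k\le N/K$. Define:

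- $X$: the men who are single or matched by a cross edge of colour greater than $k$;
- $Y$: the women who are single or matched by a cross edge of colour less than $k$.

A cross edge of colour $k$ between $X$ and $Y$ would block $M$, so there is none.

Each cross edge of $M$ whose colour is not $k$ has exactly one endpoint in $X\cup Y$. The other edges of $M$ have none. Hence
$$|X|+|Y|=2\sigma+f-f_k.$$

Let $r_u$ be the number of men in block $u$ who are not matched by a gadget edge. Gadget edges stay inside blocks, and blocks are balanced, so $r_u$ is also the number of such women. Thus $|X_u|\le r_u$ and $|Y_u|\le r_u$. Moreover $\sum_ur_u=\sigma+f$. It follows that
$$\sigma-f_k=\sum_u\bigl(|X_u|+|Y_u|-r_u\bigr)\le\sum_u\min\{|X_u|,|Y_u|\}.\qquad∎$$

**Lemma 9.** In the NO case, every stable matching leaves at most $\varepsilon N$ men single.

*Proof.* Take $k,X,Y$ from Lemma 8, and let
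$$W=\{u:\ |X_u|\ge2\delta N_0\text{ and }|Y_u|\ge2\delta N_0\}.$$
It suffices to show that $|W|\le\xi|U|$, since (5) then gives $\sigma\le(1/K+2\delta+\xi)N\le\varepsilon N$.

Fix $u\in W$. For a man $m$ of $\Gamma$, call $(m,x)$ *heavy at $u$* if $(m,u,x,i)\in X$ for at least $\delta D$ values of $i$. The pairs that are not heavy contribute at most $\delta N_0$ men to $X_u$. So at least a $\delta$ fraction of all pairs $(m,x)$ are heavy. Define heavy pairs $(w,y)$ in the same way from $Y$. The same bound holds for them.

Let $\mathcal F_u$ consist of all supersets of the sets $S(m,x)$ with $(m,x)$ heavy at $u$. Let $\mathcal G_u$ consist of all supersets of the sets $S(w,y)$ with $(w,y)$ heavy at $u$.

For each fixed $m$ and uniform $x$, the set $S(m,x)$ has distribution $\mu_p$. Averaging over $m$ gives $\mu_p(\mathcal F_u)\ge\delta$. For each fixed $w$ and uniform $y$, the set $S(w,y)$ has distribution $\mu_{q_w}$ for some $q_w\le q$. Since $\mathcal G_u$ is an up-set,
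$$\mu_q(\mathcal G_u)\ge\mathbb E_w\,\mu_{q_w}(\mathcal G_u)\ge\delta.$$
So Lemma 4 applies, and we may put $\Lambda(u)=C(\mathcal F_u)\cup C'(\mathcal G_u)$. This set has size at most $2t$.

We claim that (1) holds. Suppose it fails for $e=(u,v)$ and $e'=(u',v)$ with $u,u'\in W$. Lemma 4 gives $S\in\mathcal F_u$ and $T\in\mathcal G_{u'}$ with $\pi_e(S)\cap\pi_{e'}(T)=\emptyset$. Passing to subsets, we get a pair $(m,x)$ heavy at $u$ and a pair $(w,y)$ heavy at $u'$ that satisfy (4).

By Lemma 5 there are $i\ne j$ with $\chi(i,j)=k$, $(m,u,x,i)\in X$ and $(w,u',y,j)\in Y$. These two agents are joined by a cross edge of colour $k$, contrary to Lemma 8.

Hence (1) holds, and the NO case of Lemma 3 gives $|W|\le\xi|U|$. ∎

Lemmas 7 and 9 prove Theorem 6.

### 3.4 From single agents to large matchings

**Corollary 10.** Under the hypotheses of Theorem 6, MAX SMTI is NP-hard to approximate within any constant factor less than $1+p$. This holds on instances whose ties are all copies of ties of $\Gamma$, on the same side.

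*Proof.* Take an instance $\mathcal I$ from Theorem 6. Give each agent a new *private partner*, who accepts only that agent and is placed strictly last on that agent's list. Call the result $\mathcal I^+$. No ties are added.

A stable matching of $\mathcal I$ extends to a stable matching of $\mathcal I^+$ by matching each single agent to its private partner.

Conversely, a stable matching of $\mathcal I^+$ covers every original agent, since an uncovered one would block with its private partner. Its restriction to $\mathcal I$ is stable: private partners are ranked last, so an edge blocking the restriction would also block in $\mathcal I^+$.

Under this correspondence, a stable matching of $\mathcal I$ with $\sigma$ single men becomes one of size $(N-\sigma)+2\sigma=N+\sigma$. So it is NP-hard to distinguish optimum at least $(1+p-\varepsilon)N$ from optimum at most $(1+\varepsilon)N$. As $\varepsilon$ is arbitrary, the claim follows. ∎

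## 4. Two gadgets

Both gadgets are $L$-regular bipartite graphs in which every woman is indifferent among all her neighbours. A regular bipartite graph has a perfect matching. Here every perfect matching is stable, because no woman can strictly improve. It remains to give the families $(M_\omega)$.

### 4.1 One-sided ties

This gadget is modelled on the fractional solution behind the one-sided integrality gap of [IMY14].

**Lemma 11.** For integers $1\le r<L$ there is a $(p,q)$-gadget with strict men's lists, women's ties of length $L$, and
$$p=\frac rL\Bigl(1-\frac1L\Bigr)^r,\qquad q=1-\Bigl(1-\frac1L\Bigr)^r.$$

*Proof.* The men are the points $z\in\mathbb Z_L^{r+1}$. A *$j$-line* is a set of $L$ points that agree outside coordinate $j$. There is one woman for each $j$-line with $j\le r$. For each $(r+1)$-line $\ell$ there are $L-r$ women $(\ell,h)$, where $0\le h<L-r$.

A woman's list is a single tie containing the $L$ points of her line. A man ranks his $r+(L-r)=L$ neighbours strictly, by increasing $j$ and then by increasing $h$.

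Let $\Omega=\mathbb Z_L^{r+1}$. In $M_\omega$, man $z$ is treated as follows.

1. If $z_j=\omega_j$ for some $j\le r$, take the least such $j$ and match him to the woman of his $j$-line.
2. Otherwise, if $z_{r+1}=\omega_{r+1}+h$ with $0\le h<L-r$, match him to $(\ell,h)$, where $\ell$ is his $(r+1)$-line.
3. Otherwise he is single.

For each woman, only one point of her line has the coordinate value required to be assigned to her. So $M_\omega$ is a matching.

The coordinates $z_i$ with $i<j$ are constant along a $j$-line. For every $j\le r+1$, a woman of a $j$-line is matched exactly when $z_i\ne\omega_i$ for all $i<j$.

A blocking edge must contain a single woman. If a woman of a $j$-line is single, then $z_i=\omega_i$ along her line for some $i<j$. Every man on her line is then matched to the woman of an $i'$-line with $i'\le i<j$, whom he prefers. So $M_\omega$ is stable.

For uniform $\omega$, a man is single with probability $(1-1/L)^r\cdot r/L=p$. A woman of a $j$-line is single with probability $1-(1-1/L)^{j-1}\le q$. ∎

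### 4.2 Two-sided ties

**Lemma 12.** For $L\ge2$ there is a $(p,p)$-gadget with ties of length $L$ and $p=\frac{L-1}{2L-1}$.

*Proof.* Take one man and one woman for each $(L-1)$-element subset of $\Omega=[2L-1]$. Man $P$ and woman $Q$ are adjacent if $P\cap Q=\emptyset$. Each agent has $L$ neighbours and is indifferent among them.

In $M_\omega$, match each man $P$ with $\omega\notin P$ to the woman $\Omega\setminus(P\cup\{\omega\})$. This is a matching, and an agent is single exactly when its set contains $\omega$. Two single agents are therefore never adjacent, so $M_\omega$ is stable. Each agent is single with probability $(L-1)/(2L-1)$. ∎

## 5. Proofs of the main theorems

**Proof of Theorem 1.** We apply Corollary 10 with $d=1$, where the condition on the gadget is $p+q<1$.

For (a), use Lemma 11 with $r=L-1$. Then $p=(1-1/L)^L$ and $1-q=(1-1/L)^{L-1}>p$.

For (c), use Lemma 12. Then $2p<1$ and $1+p=\frac{3L-2}{2L-1}$.

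Parts (b) and (d) follow by taking $L$ to be a sufficiently large constant. ∎

**Proof of Theorem 2.** We apply Corollary 10 with $d=2$, where $\mathrm H_2$ is a theorem. The condition on the gadget is $(1-p)^2+(1-q)^2>1$.

For (a), use Lemma 11 with $r=0.385L$, where $L$ is a large multiple of 200. As $L\to\infty$,
$$1-q\to e^{-0.385}=0.6804\ldots,\qquad p\to0.385\,e^{-0.385}=0.2619\ldots$$
So for large $L$ we have $1-q>0.68$ and $0.26<p<0.263$. The condition holds because $0.737^2+0.68^2=1.005569>1$.

For (b), use Lemma 12 with $L=2$, which gives $p=q=1/3$. Repeating the family and adding copies of a perfect stable matching lowers $p=q$ to any rational number in $(0,1/3]$. The condition $2(1-p)^2>1$ holds for every $p<1-1/\sqrt2$, and $1-1/\sqrt2<1/3$. ∎

**Position of the ties.** In all our hard instances, each list has at most one tie, and that tie is at the head of the list. If one-sided ties occur only at the ends of lists, a $5/4$-approximation exists [HIMY15]. Under UGC, moving the ties from the end to the head therefore raises the threshold to $1+1/e$.

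**Smallest stable matchings.** Theorem 6 distinguishes instances with a stable matching of size at most $(1-p+\varepsilon)N$ from instances in which all stable matchings have size at least $(1-\varepsilon)N$. By Lemma 12, $p$ can be arbitrarily close to $1/2$. So under UGC, a minimum-size stable matching is NP-hard to approximate within any constant less than 2. This is also optimal, since every stable matching is a maximal matching.

## References

- [CKY22] G. Csáji, T. Király, Y. Yokoi. Maximum stable matching with matroids and partial orders. arXiv:2208.09583.
- [DKKMS18] I. Dinur, S. Khot, G. Kindler, D. Minzer, M. Safra. Towards a proof of the 2-to-1 games conjecture?; and On non-optimally expanding sets in Grassmann graphs. STOC 2018.
- [DMM21] S. Dudycz, P. Manurangsi, J. Marcinkowski. Tight inapproximability of minimum maximal matching on bipartite graphs and related problems. WAOA 2021.
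- [DS05] I. Dinur, S. Safra. On the hardness of approximating minimum vertex cover. *Annals of Mathematics*, 2005.
- [FMW26] Y. Fei, D. Minzer, S. Wang. On the hardness of 4-to-1 games with perfect completeness. arXiv:2610.12378.
- [Fri98] E. Friedgut. Boolean functions with low average sensitivity depend on few coordinates. *Combinatorica*, 1998.
- [HIMY07] M. Halldórsson, K. Iwama, S. Miyazaki, H. Yanagisawa. Improved approximation results for the stable marriage problem. *ACM Transactions on Algorithms*, 2007.
- [HIMY15] C.-C. Huang, K. Iwama, S. Miyazaki, H. Yanagisawa. A tight approximation bound for the stable marriage problem with restricted ties. APPROX 2015.
- [HMY19] K. Hamada, S. Miyazaki, H. Yanagisawa. Strategy-proof approximation algorithms for the stable marriage problem with ties and incomplete lists. arXiv:1902.05678.
- [IMY14] K. Iwama, S. Miyazaki, H. Yanagisawa. A 25/17-approximation algorithm for the stable marriage problem with one-sided ties. *Algorithmica*, 2014.
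- [Kav14] T. Kavitha. A size-popularity tradeoff in the stable marriage problem. *SIAM Journal on Computing*, 2014.
- [Kho02] S. Khot. On the power of unique 2-prover 1-round games. STOC 2002.
- [Kir11] Z. Király. Better and simpler approximation algorithms for the stable marriage problem. *Algorithmica*, 2011.
- [Kir13] Z. Király. Linear time local approximation algorithm for maximum stable marriage. *Algorithms*, 2013.
- [KMS17] S. Khot, D. Minzer, M. Safra. On independent sets, 2-to-2 games, and Grassmann graphs. STOC 2017.
- [KMS23] S. Khot, D. Minzer, M. Safra. Pseudorandom sets in Grassmann graph have near-perfect expansion. *Annals of Mathematics*, 2023.
- [KPT20] J. Koenemann, K. Pashkovich, N. Tofigzade. Approximating stable matchings with ties of bounded size. arXiv:2005.05228.
- [KR08] S. Khot, O. Regev. Vertex cover might be hard to approximate to within 2−ε. *Journal of Computer and System Sciences*, 2008.
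- [LP19] C.-K. Lam, C. G. Plaxton. A (1+1/e)-approximation algorithm for maximum stable matching with one-sided ties and incomplete lists. SODA 2019.
- [LP22] C.-K. Lam, C. G. Plaxton. Maximum stable matching with one-sided ties of bounded length. *Theory of Computing Systems*, 2022.
- [McD09] E. McDermid. A 3/2-approximation algorithm for general stable marriage. ICALP 2009.
- [MT26] S. Miyazaki, S. Tamaki. A single-exponential time algorithm for the maximum-cardinality weakly stable matching problem with ties and incomplete lists. arXiv:2610.39764.
- [OAI26] OpenAI. The Unique Games Theorem. Preprint, github.com/openai/math, September 2026.
- [O'D14] R. O'Donnell. *Analysis of Boolean Functions*. Cambridge University Press, 2014.
- [Pal14] K. Paluch. Faster and simpler approximation of stable matchings. *Algorithms*, 2014.
- [Yan07] H. Yanagisawa. *Approximation Algorithms for Stable Marriage Problems*. PhD thesis, Kyoto University, 2007.
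- [Yok21] Y. Yokoi. An approximation algorithm for maximum stable matching with ties and constraints. ISAAC 2021.
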